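# Negative energy implies finite-time blowup for the mass-critical nonlinear Schrödinger equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every $H^1(\mathbb R^d)$ solution of the focusing mass-critical NLS with negative energy blows up in finite time, in both time directions. The dimension and the mass are arbitrary, and neither symmetry nor finite variance is assumed. The lifespan is at most $C_d(1+M)^2/|E|$, where $M$ is the mass and $E$ the energy. We prove the same bound on tori and waveguides, below an energy threshold that is optimal up to a constant. We also treat the mass-critical Hartree and Hartree–Fock equations.

## 1. Introduction

Let $d\ge1$ and $q=2+4/d$. We study

$$
i\partial_tu+\Delta u+|u|^{q-2}u=0, \tag{1}
$$

whose conserved mass and energy are

$$
M=\int|u|^2,\qquad E=\frac12\int|\nabla u|^2-\frac1q\int|u|^q .
$$

For $u_0\in H^1(\mathbb R^d)$ there is a unique maximal solution on an interval $(-T_-,T_+)$, and $\|\nabla u(t)\|_2\to\infty$ at each finite endpoint [2]. A long-standing question is whether $E<0$ alone forces $T_\pm<\infty$.

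### Earlier results

Negative energy was known to imply finite-time blowup under any one of the following additional hypotheses:

- finite variance, $|x|u_0\in L^2$ (Vlasov–Petrishchev–Talanov [14], Glassey [4]);
- radial symmetry, with $d\ge2$ (Ogawa–Tsutsumi [10]);
- $d=1$ (Ogawa–Tsutsumi [11]);
- mass slightly above that of the ground state, in dimensions where a certain spectral property is known (Merle–Raphaël [8]).

For general data in $d\ge2$, Nawa [9] proved that the solution is unbounded in $H^1$. This leaves open the possibility of growth in infinite time.

Recently Yang [15] and Liu–Yang [7] removed the symmetry and variance assumptions for the mass-*supercritical* nonlinearities $|u|^\alpha u$ with $d\geq 2$ and $0<s_c\le\frac12$, where $s_c=\frac d2-\frac2\alpha$. They absorb their errors into a term $-\eta\|\nabla u\|_2^2$ in the virial inequality. That term is absent for (1), where $s_c=0$. The recent preprint [16] establishes the terminal mass decomposition for solutions of (1) that are assumed to blow up in finite time.

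### New results

**Theorem 1.** *For each $d\ge1$ there is a constant $C_d$ such that, for every $u_0\in H^1(\mathbb R^d)$ with $E<0$,*

$$
T_-+T_+\le C_d\,\frac{(1+M)^2}{|E|}.
$$

*In particular, the solution blows up in finite time in both directions.*

Unlike Glassey's bound, this one does not depend on how the data are spread in space.

A Galilean boost replaces $E$ by $E-|P|^2/(2M)$, where $P=\operatorname{Im}\int\bar u\nabla u$, and preserves the mass and lifespan. So every $H^1$ solution that is global in one time direction satisfies $2ME\ge|P|^2$. Travelling solitary waves give equality.

Next let $X=X_1\times\dots\times X_d$, where each $X_j$ is either $\mathbb R/L_j\mathbb Z$ or $\mathbb R$. In the second case put $L_j=\infty$. Let $L=\min_jL_j$.

A *solution* on an interval $I$ is a function $u\in C(I;H^1(X))$ that satisfies (1) in distributions and has constant mass and energy. If $d\ge5$ we also require $u\in L^q_{\rm loc}(I;W^{1,q}(X))$. The maximal solutions on $\mathbb R^d$ have all these properties [2].

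**Theorem 2.** *There is a constant $C_d$ such that every solution on $I\times X$ with*

$$
E<-C_d\,\frac{(1+M)^3}{L^2} \tag{2}
$$

*satisfies $|I|\le C_d(1+M)^2/|E|$.*

Theorem 1 is the case $L=\infty$. Together with the local theory [1, 13], Theorem 2 gives finite-time blowup for the cubic equation on rectangular tori $\mathbb T^2$ and on $\mathbb R\times\mathbb T$, under a condition on mass and energy alone. The classical periodic criteria [6, 12] require symmetry or localization of the data.

For $M\ge1$, condition (2) is optimal up to the constant. Take $X=\mathbb R^{d-1}\times\mathbb R/L\mathbb Z$. Let $Q$ be the ground state of $\Delta Q-Q+Q^{q-1}=0$ on $\mathbb R^{d-1}$, with $Q=1$ if $d=1$. Then $e^{i\lambda^2t}\lambda^{d/2}Q(\lambda x_1,\dots,\lambda x_{d-1})$ is a global solution. By Pohozaev's identity,

$$
M=L\lambda\|Q\|_2^2,\qquad E=-\frac{L\lambda^3}{dq}\|Q\|_q^q=-c_d\frac{M^3}{L^2}.
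$$

Finally, let $d\ge3$, $\kappa\in\{0,1\}$ and $u=(u_k)_{k\ge1}\in H^1(\mathbb R^d;\ell^2)$. Set

$$
\rho=|u|^2=\sum_k|u_k|^2,\quad \gamma(x,y)=\sum_ku_k(x)\overline{u_k(y)},\quad \Pi(x,y)=\rho(x)\rho(y)-\kappa|\gamma(x,y)|^2 .
$$

Consider

$$
i\partial_tu+\Delta u+\mathcal N(u)=0,\qquad
\mathcal N(u)(x)=\int\frac{\rho(y)u(x)-\kappa\gamma(x,y)u(y)}{|x-y|^2}\,dy, \tag{3}
$$

with $M=\int\rho$ and $E=\frac12\int|\nabla u|^2-\frac14\iint|x-y|^{-2}\,\Pi$. For $\kappa=0$ and one component, this is the mass-critical Hartree equation. For $\kappa=1$ it is the Hartree–Fock equation for a density matrix $\gamma$ of finite or infinite rank.

**Theorem 3.** *Every maximal $H^1$ solution of (3) with $E<0$ has lifespan at most $C_d(1+M)^3/|E|$.*

We do not claim that the powers of $1+M$ in the lifespan bounds are optimal.

### Method and credit

Our proof resembles the scheme that Hainzl, Lenzmann, Lewin and Schlein [5], building on [3], used for relativistic Hartree–Fock equations. They bound a nonnegative observable by a concave parabola. Their obstacle is a nonlinear error term to which radial estimates do not apply, because the orbitals are not radial. They handle it in three steps:

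1. Cut the error into a sequence of pieces.
2. Bound each piece through a commutator with the kinetic energy. This gains a derivative, but loses a factor that grows with the index of the piece.
3. Sum the losses against a weighted bound.

In [5] the pieces are angular momentum sectors, and the weighted bound is a moment of the angular momentum. Here the pieces are dyadic layers inside a grid of slabs. Strichartz estimates bound the $n$-th piece through a commutator $[\Delta,\chi_n]$, with loss $6^n$. The virial identity itself supplies the weights $8^{-n}$.

This estimate requires the slabs to carry little mass throughout a time interval. We obtain such slabs by minimizing the virial functional jointly over time and over the position of the grid.

Localized virial weights go back to [10, 11]. One-dimensional weights selected by a variational principle appear in [15], through a different construction.

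## 2. Preliminaries

Constants $C$ depend only on $d$. We write $\mu=1+M$, and $p'$ for the Hölder conjugate of $p$.

**Strichartz estimates** [2, Section 2.3]. Let $(p,r)=(q,q)$, or let $d\ge3$ and $(p,r)=(4,\frac{2d}{d-1})$. If $v\in C(J;L^2(\mathbb R^d))$ solves $i\partial_tv+\Delta v=f_1+f_2$ on $J=[t_1,t_2]$, then

$$
\|v\|_{L^p(J;L^r)}\le C\Big(\|v(t_1)\|_2+\|f_1\|_{L^{p'}(J;L^{r'})}+\|f_2\|_{L^1(J;L^2)}\Big). \tag{4}
$$

The estimate and its proof are the same for $\ell^2$-valued functions. We use (4) only on $\mathbb R^d$.

**The local virial identity.** Let $\psi\in C^4(X_j)$ be real and bounded, with bounded derivatives up to order four. For a solution of (1), the function $V(t)=\int\psi(x_j)|u|^2$ is $C^2$. It satisfies $V'=2\operatorname{Im}\int\psi'\bar u\,\partial_ju$ and

$$
V''=\int\Big(4\psi''|\partial_ju|^2-\psi''''|u|^2-\frac4{d+2}\psi''|u|^q\Big). \tag{5}
$$

This standard identity follows by mollifying $u$ in $x$. The nonlinearity $N=|u|^{q-2}u$ contributes

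$$
-2\operatorname{Re}\int\bar N\,(2\psi'\partial_ju+\psi''u), \tag{6}
$$

which equals the last term of (5). The passage to the limit is justified by $N\in C(I;L^2)$ if $d\le4$. If $d\ge5$, it is justified by $N\in L^{q'}_{t,x}$ and $\nabla u\in L^q_{t,x}$, locally in time.

**Scaling.** The map $u\mapsto\lambda^{d/2}u(\lambda^2t,\lambda x)$ preserves equations (1) and (3) and the mass. It multiplies $E$ by $\lambda^2$, $|I|$ by $\lambda^{-2}$, and each $L_j$ by $\lambda^{-1}$. Thus $|E||I|$ and $|E|L^2$ are invariant.

**Grids.** Let $R\ge2$ and assume $L\ge R$. Put $R_j=R$ if $L_j=\infty$, and $R_j=L_j/\lfloor L_j/R\rfloor$ otherwise. Then $R\le R_j\le2R$, and $R_j$-periodic functions are well defined on $X_j$. Set

$$
\sigma_j(y)=\operatorname{dist}(y,R_j\mathbb Z),\qquad G_j(y)=\big(1-\sigma_j(y)^2\big)_+^3 .
$$

The function $G_j$ is $C^2$, with $|G_j''|\le C$. Its integral over one period is $c_0=32/35$.

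For $a\in\mathbb R^d$, write $G_j^a(x)=G_j(x_j-a_j)$ and define

$$
S^a=\Big\{x\in X:\min_j\sigma_j(x_j-a_j)<1\Big\},\qquad
D^a(t)=\sum_{j=1}^d\int_XG_j^a\,|\partial_ju(t)|^2 .
$$

So $S^a$ is a grid of slabs of width 2, and $D^a$ measures only the derivative normal to each slab.

## 3. The estimate on a grid of small mass

**Lemma 4.** *There is $\varepsilon\in(0,1)$, depending only on $d$, with the following property. Let $u$ solve (1) on a compact interval $J$, and suppose that $\|u(t)\|_{L^2(S^a)}\le\varepsilon$ for all $t\in J$. Then*

$$
\sum_{j=1}^d\int_J\int_XG_j^a|u|^q\,dx\,dt\le1+|J|+\int_JD^a\,dt .
$$

*Proof.* By translation we may take $a=0$. Write $D=D^0$ and fix $j$.

**Step 1: layers.** For $n\ge1$ let

$$
S_n=\{x\in X:\sigma_j(x_j)<1-2^{-n}\},\qquad A_n=\int_J\int_{S_n}|u|^q .
$$

If $\sigma_j(x_j)<1$, the least $n\geq 1$ with $x\in S_n$ satisfies $1-\sigma_j(x_j)\le2^{1-n}$. Also $(1-\sigma_j)_+^3\le G_j\le8(1-\sigma_j)_+^3$. Therefore

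$$
G_j(x_j)\le64\sum_{n\ge1}8^{-n}\mathbf 1_{S_n}(x),\qquad G_j(x_j)\ge8^{-n}\ \text{ on }S_n . \tag{7}
$$

Since $u\in C(J;H^1)\subset C(J;L^q)$, the $A_n$ are bounded in $n$. Hence $A:=\sum_{n\ge1}8^{-n}A_n$ is finite.

**Step 2: commutators.** Choose smooth $R_j$-periodic functions $\chi_n(x_j)$, with values in $[0,1]$, such that:

- $\chi_n=1$ on $S_n$;
- $\chi_n=0$ where $\sigma_j\ge1-3\cdot2^{-n-2}$;
- $|\chi_n'|\le C2^n$ and $|\chi_n''|\le C4^n$.

The support of $\chi_n$ lies in $S_{n+1}$, at distance at least $2^{-n-2}$ from the complement of $S_{n+1}$.

To treat compact factors, regard $u$ as a function on $\mathbb R^d$ that is periodic in the compact directions. Let $\zeta(x)=\prod_k\zeta_k(x_k)$, where $\zeta_k\equiv1$ if $L_k=\infty$. If $L_k<\infty$, choose a smooth $\zeta_k$ with values in $[0,1]$, equal to 1 on $[0,L_k]$, supported in $[-\frac12,L_k+\frac12]$, and with $|\zeta_k'|+|\zeta_k''|\le C$. When $X=\mathbb R^d$, simply $\zeta\equiv1$.

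The support of $\zeta$ covers $X$ at most $2^d$ times. Since each finite $L_k$ lies in $R_k\mathbb Z$, we have $G_k\ge(3/4)^3$ on $\operatorname{supp}\zeta_k'$.

The function $v_n=\zeta\chi_nu$ solves, on $\mathbb R^d$,

$$
i\partial_tv_n+\Delta v_n=-\zeta\chi_n|u|^{q-2}u+f_n,
$$

where

$$
f_n=[\Delta,\zeta\chi_n]u=2\zeta\chi_n'\,\partial_ju+2\chi_n\nabla\zeta\cdot\nabla u+\Delta(\zeta\chi_n)\,u .
$$

Each derivative of $u$ in this formula is controlled by $D$ on the set where it occurs. By (7),

$$
\|f_n(t)\|_2\le C\big(2^n8^{n/2}D^{1/2}+D^{1/2}+4^n\varepsilon\big)\le C\,6^n\big(1+D(t)\big). \tag{8}
$$

Now (4) gives, for every compact subinterval $J'\subset J$,

$$
\|u\|_{L^q(J'\times S_n)}\le C\Big(\varepsilon+\|u\|_{L^q(J'\times S_{n+1})}^{q-1}+6^n\int_{J'}(1+D)\,dt\Big). \tag{9}
$$

**Step 3: subdivision in time.** Define

$$
b_n(t)=\varepsilon^{-q'}\|u(t)\|_{L^q(S_{n+1})}^q+\varepsilon^{-1}6^n\big(1+D(t)\big).
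$$

Divide $J$ into at most $1+\int_Jb_n$ intervals $J'$, each with $\int_{J'}b_n\le1$. On each $J'$, all three terms in the parentheses of (9) are at most $\varepsilon$. For the middle term, this uses $q'(q-1)/q=1$.

Hence $\int_{J'}\int_{S_n}|u|^q\le C\varepsilon^q$. Summing over the intervals gives

$$
A_n\le C\varepsilon^q+C\varepsilon^{q-q'}A_{n+1}+C\varepsilon^{q-1}6^n\int_J(1+D)\,dt . \tag{10}
$$

**Step 4: summation.** Multiply (10) by $8^{-n}$ and sum over $n\ge1$. Since $\sum(6/8)^n<\infty$ and $\sum8^{-n}A_{n+1}\le8A$,

$$
A\le C\varepsilon^{q-q'}A+C\varepsilon^{q-1}\Big(1+\int_J(1+D)\,dt\Big).
$$

We have $q>2>q'$ and $A<\infty$. For small $\varepsilon$ we may therefore absorb the first term on the right. By (7),

$$
\int_J\int_XG_j^0|u|^q\le64A\le C\varepsilon^{q-1}\Big(1+|J|+\int_JD\,dt\Big).
$$

Sum over $j$, and decrease $\varepsilon$ so that $dC\varepsilon^{q-1}\le1$. ∎

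## 4. Choosing the grid

Given $\varepsilon\in(0,1)$, fix

$$
R=\frac{11\,d\,\mu}{\varepsilon^2}, \tag{11}
$$

and continue to assume $L\ge R$.

The function $g_j=(R_j/c_0)G_j$ is nonnegative and has mean 1. So there is an $R_j$-periodic $C^4$ function $\varphi_j$ with

$$
\varphi_j''=1-g_j,\qquad \min\varphi_j=0 .
$$

Since $\varphi_j''\le1$, Taylor's formula at a nearest minimum point gives $0\le\varphi_j\le R_j^2/8\le R^2$.

Define

$$
F(a,t)=\sum_{j=1}^d\int_X\varphi_j(x_j-a_j)\,|u(t,x)|^2\,dx,\qquad W(t)=\min_{a\in\mathbb R^d}F(a,t).
$$

The function $F$ is jointly continuous, periodic in $a$, and $C^2$ in $t$. It satisfies

$$
0\le F\le dR^2\mu . \tag{12}
$$

The next lemma shows that a grid which nearly minimizes $F$ carries little mass.

**Lemma 5.** *If $F(a,t)\le W(t)+\mu$, then $\|u(t)\|_{L^2(S^a)}\le\varepsilon$.*

*Proof.* For every $y\in\mathbb R$,

$$
\varphi_j(y+3)+\varphi_j(y-3)-2\varphi_j(y)=9-\int_{-3}^3(3-|z|)\,g_j(y+z)\,dz .
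$$

If $\sigma_j(y)<1$, then $[y-2,y+2]$ contains a whole bump of $g_j$, whose integral is $R_j\ge R$. So for all $y$ the right side is at most $9-R\,\mathbf 1_{\{\sigma_j(y)<1\}}$.

Put $y=x_j-a_j$ and integrate against $|u|^2$. Since $F(a\pm3e_j,t)\ge W(t)\ge F(a,t)-\mu$,

$$
-2\mu\le F(a+3e_j,t)+F(a-3e_j,t)-2F(a,t)\le9M-R\int_{\{\sigma_j(x_j-a_j)<1\}}|u|^2 .
$$

The last integral is therefore at most $11\mu/R=\varepsilon^2/d$. Sum over $j$. ∎

A grid that minimizes $F$ at one time need not remain a near-minimizer. We overcome this by minimizing over time as well.

**Lemma 6.** *Let $B\ge\mu$ and $\Lambda\ge B^2/\mu$. Suppose that*

$$
\partial_tF(a,t_0+\tau)-\partial_tF(a,t_0)\le B-6\Lambda\tau \tag{13}
$$

*whenever $[t_0,t_0+\tau]\subset I$ and $F(a,t)\le W(t)+\mu$ on that interval. Then*

$$
|I|\le2+2R\sqrt{d\mu/\Lambda}.
$$

*Proof.* Let $T=R\sqrt{d\mu/\Lambda}$. If $|I|>2T+2$, translate time so that $[-T-1,T+1]\subset I$.

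Let $(a,t_0)$ minimize $F(a,t)+\Lambda t^2$ over $\mathbb R^d\times[-T-1,T+1]$, and let $m$ be the minimum. By (12),

$$
\Lambda t_0^2\le m\le F(0,0)\le\Lambda T^2,
$$

so $|t_0|\le T$. For $0\le\tau\le1$ set

$$
H(\tau)=F(a,t_0+\tau)+\Lambda(t_0+\tau)^2-m .
$$

Since $t_0$ is an interior minimum point, $H(0)=H'(0)=0$. Moreover $W(t)+\Lambda t^2\ge m$ on $[-T-1,T+1]$. It follows that

$$
0\le F(a,t_0+\tau)-W(t_0+\tau)\le H(\tau). \tag{14}
$$

Let $\tau_*\in(0,1]$ be maximal such that $H\le\mu$ on $[0,\tau_*]$. By (14), inequality (13) applies for every $\tau\le\tau_*$. It gives $H'(\tau)\le B-4\Lambda\tau$, and hence

$$
H(\tau)\le B\tau-2\Lambda\tau^2\le\frac{B^2}{8\Lambda}\le\frac\mu8\qquad(0\le\tau\le\tau_*).
$$

By continuity, $\tau_*=1$. But $\Lambda\ge B^2/\mu\ge B$, so $H(1)\le B-2\Lambda<0$. This contradicts (14). ∎

## 5. Proof of Theorems 1 and 2

Take $\varepsilon$ from Lemma 4 and $R$ from (11). Assume for the moment that $L\ge R$.

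Apply (5) with $\psi=\varphi_j(\cdot-a_j)$ and sum over $j$. Since $8E=4\int|\nabla u|^2-\frac{4d}{d+2}\int|u|^q$, we obtain

$$
\partial_t^2F=8E+\sum_j\frac{R_j}{c_0}\int\Big(-4G_j^a|\partial_ju|^2+(\partial_j^2G_j^a)|u|^2+\frac4{d+2}G_j^a|u|^q\Big).
$$

Suppose $F(a,t)\le W(t)+\mu$ on $J=[t_0,t_0+\tau]$. By Lemma 5, $\|u(t)\|_{L^2(S^a)}\le\varepsilon$ on $J$. The functions $\partial_j^2G_j^a$ are bounded and vanish outside $S^a$. Using $R\le R_j\le2R$ and $\frac4{d+2}\le\frac43$, we get on $J$

$$
\partial_t^2F\le8E+\frac R{c_0}\Big(-4D^a+C+\frac83\sum_j\int G_j^a|u|^q\Big).
$$

Integrate over $J$ and apply Lemma 4. Since $\frac83<4$, the terms containing $D^a$ have a nonpositive sum. Thus, for a constant $C_1=C_1(d)\ge1$,

$$
\partial_tF(a,t_0+\tau)-\partial_tF(a,t_0)\le8E\tau+C_1R\,(1+\tau). \tag{15}
$$

Set $B=C_1R$ and $\Lambda=B^2/\mu$. Then $\Lambda\ge B\ge\mu$. Each of $R$, $B$ and $\Lambda$ is $\mu$ times a constant depending only on $d$.

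Now let $u$ satisfy (2), with $C_d$ so large that $C_d\mu^3\ge\Lambda R^2$. Rescale $u$ so that $E=-\Lambda$. This does not change $\mu$. Condition (2) is scale invariant, so after rescaling $L\ge R$, and (15) is available.

The right side of (15) is now $-8\Lambda\tau+B+B\tau\le B-7\Lambda\tau$. So (13) holds, and Lemma 6 gives

$$
|E||I|\le\Lambda\Big(2+2R\sqrt{d\mu/\Lambda}\Big)\le C\mu^2 .
$$

Since $|E||I|$ is scale invariant, Theorem 2 follows after enlarging $C_d$. Theorem 1 is the case $X=\mathbb R^d$. ∎

## 6. Proof of Theorem 3

Here $X=\mathbb R^d$, so $R_j=R$ and $\zeta\equiv1$. By the Hardy, Sobolev and Hardy–Littlewood–Sobolev inequalities, $\mathcal N$ is Lipschitz on bounded subsets of $H^1(\mathbb R^d;\ell^2)$. The usual local theory and conservation laws follow as in [2].

Let $U=|\cdot|^{-2}*\rho$. Since $|\gamma(x,y)|\le|u(x)||u(y)|$,

$$
0\le\Pi(x,y)\le\rho(x)\rho(y),\qquad|\mathcal N(u)|\le2U|u| . \tag{16}
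$$

Lemmas 5 and 6 do not use the form of the nonlinearity. It remains to replace Lemma 4 and inequality (15).

**The grid estimate.** Suppose $\|u(t)\|_{L^2(S^a)}\le\varepsilon$ on $J$. Take $a=0$, fix $j$, and use the sets $S_n$ and cutoffs $\chi_n$ of Section 3. Put

$$
r=\frac{2d}{d-1},\qquad U_n=|\cdot|^{-2}*(\mathbf 1_{S_n}\rho),\qquad \widetilde A_n=\int_J\|u\|_{L^r(S_n)}^4\,dt .
$$

The $\widetilde A_n$ are bounded in $n$, because $H^1\subset L^r$. The separation of $\operatorname{supp}\chi_n$ from the complement of $S_{n+1}$, and the Hardy–Littlewood–Sobolev inequality, give

$$
U\le U_{n+1}+4^{n+2}M\ \text{ on }\operatorname{supp}\chi_n,\qquad
\|U_{n+1}\|_{L^d}\le C\|u\|_{L^r(S_{n+1})}^2 . \tag{17}
$$

By (16) and (17), $\chi_n\mathcal N(u)$ is a sum of two functions. Since $\frac1{r'}=\frac1d+\frac1r$, the first has $L^{r'}$ norm at most $C\|u\|_{L^r(S_{n+1})}^3$. The second has $L^2$ norm at most $C4^nM$.

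The commutator bound (8) is unchanged. So (4) gives, for $J'\subset J$,

$$
\|u\|_{L^4(J';L^r(S_n))}\le C\Big(\varepsilon+\|u\|_{L^4(J';L^r(S_{n+1}))}^3+6^n\int_{J'}(\mu+D)\,dt\Big).
$$

Subdivide $J$ as in Step 3, now with

$$
b_n=\varepsilon^{-4/3}\|u\|_{L^r(S_{n+1})}^4+\varepsilon^{-1}6^n(\mu+D).
$$

This yields

$$
\widetilde A_n\le C\varepsilon^4+C\varepsilon^{8/3}\widetilde A_{n+1}+C\varepsilon^36^n\int_J(\mu+D)\,dt .
$$

For small $\varepsilon$, summation as in Step 4 gives

$$
\sum_{n\ge1}8^{-n}\widetilde A_n\le C\varepsilon^3\Big(1+\int_J(\mu+D)\,dt\Big).
$$

By (17) and Hölder's inequality, $\int_{S_n}U\rho\le C\|u\|_{L^r(S_{n+1})}^4+C4^nM$. Combine this with (7), sum over $j$, and fix $\varepsilon=\varepsilon(d)$ small. We obtain

$$
\sum_j\int_J\int G_j^a\,U\rho\le1+C\mu|J|+\int_JD^a\,dt . \tag{18}
$$

**The virial inequality.** Direct computation gives

$$
\overline{\mathcal N(u)}\cdot u=\int\frac{\Pi(x,y)}{|x-y|^2}\,dy,\qquad
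2\operatorname{Re}\,\overline{\mathcal N(u)}\cdot\partial_ju=\int\frac{\partial_{x_j}\Pi(x,y)}{|x-y|^2}\,dy .
$$

The first expression is real, so the formula for $V'$ is unchanged. Insert both expressions in (6), regularize the kernel, integrate by parts, and symmetrize in $x$ and $y$. After the regularization is removed, the last term of (5) is replaced by

$$
-2\iint\frac{\big(\psi'(x_j)-\psi'(y_j)\big)(x_j-y_j)}{|x-y|^4}\,\Pi(x,y)\,dx\,dy .
$$

For $\psi=\varphi_j(\cdot-a_j)$ we have

$$
\psi'(x_j)-\psi'(y_j)=\Big(1-\frac R{c_0}\overline G_j(x,y)\Big)(x_j-y_j),
$$

where $\overline G_j(x,y)$ is the mean of $G_j^a$ over the segment from $x$ to $y$. The function $\sqrt{G_j}$ is Lipschitz with an absolute constant, so

$$
\overline G_j(x,y)\le2G_j^a(x)+C|x-y|^2 .
$$

Summing over $j$ and using (16), we find

$$
\partial_t^2F\le8E+\frac R{c_0}\Big(-4D^a+C\mu^2+4\sum_j\int G_j^a\,U\rho\Big).
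$$

Choose $R$ by (11), with the present $\varepsilon$. If $F(a,t)\le W(t)+\mu$ on $[t_0,t_0+\tau]$, then Lemma 5 and (18) give

$$
\partial_tF(a,t_0+\tau)-\partial_tF(a,t_0)\le8E\tau+C_2R\,(1+\mu^2\tau),
$$

with $C_2=C_2(d)\ge1$.

Set $B=C_2R\ge\mu$ and $\Lambda=\mu B^2$, and rescale so that $E=-\Lambda$. Since $B\mu^2\le\Lambda$, inequality (13) holds. Lemma 6 gives $|I|\le2+2\sqrt d/C_2$. Hence $|E||I|\le C\Lambda\le C\mu^3$, and this bound is scale invariant. ∎
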